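\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dfemph}[1]{\textbf{#1}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\AW}{\mathbf{A}_W}
\newcommand{\A}{\mathsf{A}}
\newcommand{\AH}{\mathsf{AH}}
\newcommand{\AY}{\mathsf{AY}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HHH}{\mathsf{HHH}}
\newcommand{\Br}{\mathit{Br}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\grw}{\mathrm{gr}^{\mathbf{w}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
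\DeclareMathOperator{\Co}{Co}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Feg}{Feg}
\DeclareMathOperator{\Deg}{Deg}

\begin{document}

\title{Hard Lefschetz for the $\mathbf{A}_W$ Trace of a Finite Coxeter Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any Weyl group $W$, Trinh refined Khovanov--Rozansky homology to a trace on the Hecke category valued in modules over $\AW = \C[W] \ltimes \Sym(\V)$.
We construct this trace for every finite Coxeter group and prove that:
(1) It contains Khovanov--Rozansky homology as a summand.
In particular, the Hochschild homology of any Soergel bimodule is free.
(2) After $y$-ification, its value on every braid satisfies a hard Lefschetz theorem.
This extends the $q \leftrightarrow t$ symmetry of link homology from type $A$ to all finite types.
(3) Its character is given by Lusztig's exotic Fourier transform.
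Hence Hochschild homology categorifies Gomi's Markov trace in all finite types, including $H_3$ and $H_4$.

We also prove Trinh's curious Lefschetz conjecture for the Steinberg stacks of positive elliptic braids.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Summary}

Let $(W, S)$ be a finite Coxeter system, and let $\V$ be its reflection representation over $\C$, of dimension $r$.
We grade $R = \Sym(\V)$ and $\AW = \C[W] \ltimes R$ by putting $\V$ in degree $2$.
Rouquier \cite{Ro} attaches to each element $\beta$ of the braid group $\Br_W$ a complex $F_\beta$ of Soergel bimodules over $R$.
Termwise Hochschild homology gives vector spaces
\[
\HHH_i^{j,k}(\beta) = \mathrm{H}^k(\HH_i(F_\beta))^j,
\]
where $j$ is the internal degree.
For symmetric groups, they form the reduced Khovanov--Rozansky homology of the closure of $\beta$.

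When $W$ is the Weyl group of a semisimple group $G$, Trinh \cite{Tr} used sheaves on the unipotent locus to build a monoidal trace $\AH$, valued in bigraded $\AW$-modules.
On a positive braid, it is the homology of a Steinberg stack $[\cZ(\beta)/G]$.
Its $\Lambda^i\V$-isotypic components recover $\HHH$, and its Euler characteristic is given by Lusztig's exotic Fourier transform.
That formula makes sense for any finite Coxeter group, although the construction of the functor does not.
The formula also has a palindromic symmetry.
Trinh predicted that the symmetry lifts to $\AH$, by way of a curious Lefschetz property of the Steinberg stacks.

We remove the crystallographic hypothesis and prove the predicted symmetry, for braids that need not be positive.
Our model for the trace is the coend
\[
\A(M) = \int^{B} \Hom(B, B \otimes_R M)
\]
over Soergel bimodules $B$.
It is a morphism space in the horizontal trace, as anticipated in \cite[Conj.\ 14]{Tr}.
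It carries a $W$-action, which cuts out Hochschild homology.
It also carries a filtration, which is not $W$-stable, but which breaks Rouquier complexes into Koszul complexes.
Our Lefschetz operator commutes with the action and preserves the filtration.
This lets us avoid the reduction by Markov moves used in type $A$.

\subsection{Outline and Results}

In Section \ref{sec:flags}, we review costandard flags and filter Rouquier complexes.
In Section \ref{sec:trace}, we study $\A$.
We set $\AH^{j,k}(\beta) = \mathrm{H}^k(\A(F_\beta))^j$.

\begin{mainthm}\label{thm:trace}
Let $W$ be any finite Coxeter group, and let $M, M'$ be Soergel bimodules.
\begin{enumerate}
\item $\A(M)$ is a finitely generated, graded, projective $\AW$-module.
There are natural isomorphisms $\A(M \otimes_R M') \simeq \A(M' \otimes_R M)$.
\item There are natural isomorphisms $\HH_i(M) \simeq (\Lambda^i \V \otimes \A(M))^W$, and $\HH_i(M)$ is free over $R$.
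\end{enumerate}
In particular, $\HHH_i(\beta) \simeq (\Lambda^i\V \otimes \AH(\beta))^W$ for all $\beta \in \Br_W$.
\end{mainthm}

For Weyl groups, $\A$ is the covariant form of Trinh's functor (see \S\ref{subsec:weyl}), so this extends \cite[Thm.\ 3]{Tr}.
The isomorphism $\A(R) \simeq \AW$ is due to Elias--Lauda \cite{EL}, and a derived version to Gorsky--Hogancamp--Wedrich \cite{GHW}.
In type $A$, Queffelec--Rose--Sartori showed that $\HHH$ factors through the horizontal trace \cite{QRS}.
Freeness was proved by Rasmussen in type $A$ \cite{Ra}, by Webster--Williamson for Weyl groups \cite{WW}, and by C.\ Li for dihedral groups \cite{Li}.
To our knowledge, it is new in types $H_3$ and $H_4$.

In Section \ref{sec:lefschetz}, we define the $y$-ification $\AY(\beta)$ of $\AH(\beta)$, following Gorsky--Hogancamp \cite{GH}.
We call $\beta$ \dfemph{elliptic} if its image $w \in W$ satisfies $\V^w = 0$.
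In type $A$, this means that $\beta$ closes up to a knot.

\begin{mainthm}\label{thm:lefschetz}
Let $W$ be any finite Coxeter group and $\beta \in \Br_W$ any braid.
Let $w$ be its image in $W$, and let $\rho = r - \dim \V^w$.
Then $\AY(\beta)$ lies in internal degrees congruent to $\rho$ modulo $2$, and has an $\AW$-linear endomorphism $L$ such that
\[
L^j : \AY^{-\rho - 2j,\, k}(\beta) \xrightarrow{\sim} \AY^{-\rho + 2j,\, k - 2j}(\beta)
\]
for all $j \geq 0$ and all $k$.
If $\beta$ is elliptic, then $\AY(\beta) = \AH(\beta)$, and this module is finite-dimensional.
\end{mainthm}

\begin{maincor}\label{cor:symmetry}
For all elliptic $\beta \in \Br_W$ and all $i, j, k$, we have
\[
\HHH_i^{2i - r - 2j,\, k}(\beta) \simeq \HHH_i^{2i - r + 2j,\, k - 2j}(\beta).
\]
\end{maincor}

The corollary follows by taking isotypic components, and the same argument treats the $y$-ified homology of an arbitrary braid.
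In type $A$, it is the symmetry conjectured by Dunfield--Gukov--Rasmussen, and proved by Oblomkov--Rozansky \cite{OR} and by Gorsky--Hogancamp--Mellit \cite{GHM}.
Our $L$ is modeled on the operator $F_2$ of \cite{GHM}, and the reduction to Koszul complexes is also their idea.
In other types, the closest results we know concern one extreme Hochschild degree, for special braids in Weyl groups.
They come from Richardson and braid varieties \cite{GL, GLSB}.

In Section \ref{sec:stacks}, we treat the stacks $[\cU(\beta)/G]$ and $[\cZ(\beta)/G]$ of \cite{Tr}.
We work over $\C$, and write $\mathbf{w}$ for the weight filtration.

\begin{mainthm}\label{thm:stacks}
Let $G$ be a connected semisimple group, and let $\beta$ be a positive elliptic braid of length $n$.
Then $[\cU(\beta)/G]$ and $[\cZ(\beta)/G]$ have dimension $d = n - r$.
There is a class $\omega \in \mathrm{H}^2([\cU(\beta)/G])$ such that, for either stack $\mathfrak{X}$, cup product gives
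\[
\omega^j : \grw_{d - 2j} \mathrm{H}_c^i(\mathfrak{X}) \xrightarrow{\sim} \grw_{d + 2j} \mathrm{H}_c^{i + 2j}(\mathfrak{X})
\]
for all $j \geq 0$ and all $i$.
Only even weights occur.
For $[\cZ(\beta)/G]$, these isomorphisms commute with the Springer action.
\end{mainthm}

This is the assertion about stacks in \cite[Conj.\ 16]{Tr}, with the Lefschetz class taken in ordinary cohomology.
The conjecture makes a parallel assertion about the varieties $\cU(\beta)$ and $\cZ(\beta)$ themselves, which is false.
Indeed, $\cU(1)$ is the cotangent bundle of the flag variety, and its weights in $\mathrm{H}_c^\ast$ run from $\dim \cU(1)$ to $2\dim \cU(1)$.
The $2$-forms and the method in our proof are adapted from Mellit's work on character varieties \cite{Me}.
The strata are the Deodhar-type strata whose points were counted by Trinh--Williams \cite{TW}.

In Section \ref{sec:characters}, we decategorify.
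Put $q = v^2$ and $[\Sym \V] = \sum_i q^i \Sym^i \V$.
For each irreducible character $\phi$ of $W$, let $\phi_v$ be the corresponding character of the Hecke algebra.
Let $\{-,-\}$ be the exotic Fourier transform \cite{Lu84, Lu94}, restricted to the irreducible characters of $W$.

\begin{mainthm}\label{thm:fourier}
For any finite Coxeter group $W$ and any $\beta \in \Br_W$, we have
\[
\sum_{j,k} (-1)^k v^j\, [\AH^{j,k}(\beta)] = \sum_{\phi, \psi} \{\phi, \psi\}\, \phi_v(\beta)\, \psi \cdot [\Sym \V].
\]
\end{mainthm}

Gomi's Markov trace $\mathsf{tr}$ \cite{Go} is defined by pairing the right-hand side with the exterior powers of $\V$.
In the normalization of \cite[\S 7]{Tr}, Theorems \ref{thm:trace} and \ref{thm:fourier} therefore give:

\begin{maincor}\label{cor:gomi}
For any finite Coxeter group $W$ and any $\beta \in \Br_W$, we have
\[
\sum_{i,j,k} (-1)^{i+k} a^{-2i} v^{j - 2i} \dim \HHH_i^{j,k}(\beta) = \left(\frac{1 - a^{-2}}{1 - q}\right)^{r} \mathsf{tr}(\beta).
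\]
\end{maincor}

For Weyl groups, Theorem \ref{thm:fourier} is \cite[Thm.\ 5]{Tr} and Corollary \ref{cor:gomi} is due to Webster--Williamson \cite{WW}.
The dihedral case of the corollary was stated by Lasy and proved in \cite{Li}.
Our contribution is Theorem \ref{thm:fourier} in the noncrystallographic types, and hence the corollary in types $H_3$ and $H_4$.
The proof uses Theorem \ref{thm:lefschetz}, along with a short character computation in Appendix \ref{sec:regular}.

\subsection{Questions}

We expect $L$ to correspond to cup product with a multiple of $\omega$, but do not prove this.
The proofs of Theorems \ref{thm:lefschetz} and \ref{thm:stacks} share only Lemma \ref{lem:seifert}.
It would also be good to have a proof of Theorem \ref{thm:fourier} that avoids the classification of Coxeter groups.
We do not address the action of the rational DAHA conjectured in \cite{Tr}.

\section{Costandard Flags}\label{sec:flags}

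\subsection{}

In Sections \ref{sec:flags}--\ref{sec:lefschetz}, we allow $\V$ to be the complexification of any Euclidean space on which $W$ acts as a reflection group, so $\V^W$ may be nonzero.
The simple roots satisfy $(\alpha_s, \alpha_s) = 2$.
We write $\otimes_R$ as juxtaposition, and $\Hom$ for bimodule maps of all degrees.
We set $M(1)^j = M^{j+1}$, so $R(-j)$ has graded rank $\grk R(-j) = v^j$.
The Hecke algebra $H_W$ has the relations $(\sigma_s - v)(\sigma_s + v^{-1}) = 0$, standard basis $\sigma_z$, and Kazhdan--Lusztig basis $C_z$, where $C_s = \sigma_s + v^{-1}$.

Let $R_z$ be $R$ with right action $m \cdot f = z(f)m$, and let $\nabla_z = R_z(|z|)$, where $|z|$ is the length of $z$.
For a bimodule $N$ supported on the graphs of the elements of $W$, let $\Gamma_i N$ be the part supported on the graphs of elements of length $\leq i$.
We say that $N$ has a \dfemph{$\nabla$-flag} if each $\Gamma_i N/\Gamma_{i-1}N$ is a finite direct sum of shifts of bimodules $\nabla_z$ with $|z| = i$.
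In this case, we set
\[
\Co_z(N) = \Hom(\nabla_z, \Gamma_{|z|}N/\Gamma_{|z|-1}N),
\qquad
\ch(N) = \sum_z \grk \Co_z(N)\, \sigma_{z^{-1}}^{-1}.
\]
We use the following results of Soergel \cite[\S\S 5--6]{So}, Williamson \cite{Wi}, and Elias--Williamson \cite{EW}.
Here $B$ is a Soergel bimodule and $N$ has a $\nabla$-flag.
\begin{itemize}
\item[(S1)] $B$ and $NB$ have $\nabla$-flags, and $\ch(NB) = \ch(N)\ch(B)$.
\item[(S2)] $\Hom(B, N)$ is free as a left and as a right $R$-module, and its graded rank is a linear function of $\ch(N)$.
\item[(S3)] The quotient of $B/[R, B]$ by its torsion is free of graded rank $\tau(\ch B)$, where $\tau(\sigma_e) = 1$ and $\tau(\sigma_z) = 0$ for $z \neq e$.
\item[(S4)] The indecomposable Soergel bimodules are the shifts of bimodules $B_z$ with $\ch(B_z) = C_z$.
The degree-zero endomorphisms of $B_z$ are scalars, the monoidal dual of $B_z$ is $B_{z^{-1}}$, and $B_{w_0}$ is a shift of $R \otimes_{R^W} R$.
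\end{itemize}

Call a short exact sequence of bimodules with $\nabla$-flags \dfemph{$\nabla$-exact} if $\ch$ is additive on it (\emph{cf.}\ \cite{LW}).
By (S1), the functor $(-)B$ preserves $\nabla$-exactness.
The functors $\Gamma_i$ and $\Hom(B, -)$ are left exact, so counting dimensions shows that they are exact on $\nabla$-exact sequences.
It follows that $\Co_z$ is too.

\subsection{}

Recall that $B_s = R \otimes_{R^s} R(1)$ fits into exact sequences
\[
0 \to R(-1) \xrightarrow{\iota} B_s \to R_s(1) \to 0,
\qquad
0 \to R_s(-1) \to B_s \xrightarrow{\pi} R(1) \to 0,
\]
where $\iota(1) = \frac12(\alpha_s \otimes 1 + 1 \otimes \alpha_s)$ and $\pi$ is multiplication.
The first becomes $\nabla$-exact after we apply $\nabla_z(-)$ with $zs > z$.
The second does so for $zs < z$.

The Rouquier complexes of $\sigma_s$ and $\sigma_s^{-1}$ are
\[
F_s^+ = [B_s \xrightarrow{\pi} R(1)], \qquad F_s^- = [R(-1) \xrightarrow{\iota} B_s],
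\]
with $B_s$ in cohomological degree $0$.
Let $\eta$ be the map in the opposite direction: namely, $\iota$ on $F_s^+$ and $\pi$ on $F_s^-$.
It has internal degree $2$ and cohomological degree $-1$.
The exact sequences above give $\eta$-stable subcomplexes and quotients:
\begin{equation}\label{eq:table}
\begin{array}{c|cc|cc}
 & \multicolumn{2}{c|}{zs > z} & \multicolumn{2}{c}{zs < z}\\
 & \text{sub} & \text{quotient} & \text{sub} & \text{quotient}\\ \hline
F_s^+ & \text{Koszul} & R_s(1) & R_s(-1) & \text{contractible}\\
F_s^- & \text{contractible} & R_s(1) & R_s(-1) & \text{Koszul}
\end{array}
\end{equation}
Here, \dfemph{Koszul} means $[R(-1) \xrightarrow{\alpha_s} R(1)]$ with $\eta = 1$, and \dfemph{contractible} means a shift of $[R \xrightarrow{1} R]$.
We call the entries $R_s(\pm 1)$ \dfemph{twisted}; on them, $\eta = 0$.
Each of the four sequences is termwise $\nabla$-exact after we apply $\nabla_z(-)$.

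The next lemma is essentially due to Libedinsky--Williamson \cite{LW}.

\begin{lem}\label{lem:resolution}
Let $z = s_1 \cdots s_n$ be reduced, and let $F_z^- = F_{s_1}^- \cdots F_{s_n}^-$.
There is a map $F_z^- \to \nabla_z$ that becomes a quasi-isomorphism under $\Hom(B, -)$ and under $\Co_z((-)M)$, for all Soergel bimodules $B$ and $M$.
\end{lem}

\begin{proof}
Put $z_j = s_1 \cdots s_j$.
Compose the maps $\nabla_{z_{j-1}} F_{s_j}^- \cdots F_{s_n}^- \to \nabla_{z_j} F_{s_{j+1}}^- \cdots F_{s_n}^-$ given by \eqref{eq:table}.
Each is a termwise $\nabla$-exact surjection with contractible kernel.
\end{proof}

Now let $F = F_1 \cdots F_n$, where $F_j = F_{s_j}^\pm$ is arbitrary.
Let $\eta_j$ be $\eta$ acting on the $j$th factor, with the Koszul sign rule, so that the $\eta_j$ anticommute.
For $x \in \V$ and $0 \leq j \leq n$, let $x^{(j)}$ be multiplication by $x$ to the right of the first $j$ factors.

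\begin{lem}\label{lem:deodhar}
For all $z \in W$, the complex $\Co_z(\nabla_z F)$ has a finite filtration stable under the $\eta_j$ and $x^{(j)}$.
Its subquotients take the form $P_1 \cdots P_n$, where each $P_j$ is a subquotient of $F_j$ from \eqref{eq:table}, and the tensor product of the twisted factors is $R$.
\end{lem}

\begin{proof}
Put $z_0 = z$.
Suppose that we have chosen $P_1, \ldots, P_{j-1}$ so that $\nabla_z P_1 \cdots P_{j-1}$ is a complex of shifts of $\nabla_{z_{j-1}}$.
Cut $F_j$ into two pieces by the entry of \eqref{eq:table} for $z_{j-1}$.
This gives a termwise $\nabla$-exact sequence with middle term $\nabla_z P_1 \cdots P_{j-1} F_j \cdots F_n$, which remains exact under $\Co_z$.
Let $P_j$ be either piece.
Put $z_j = z_{j-1}s_j$ if $P_j$ is twisted, and $z_j = z_{j-1}$ otherwise.

At the end, $\Co_z(\nabla_z P_1 \cdots P_n)$ vanishes unless $z_n = z$.
If $z_n = z$, then the twisted factors go up as often as down, so their shifts cancel and their product is $R$.
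In this case, $\Co_z(\nabla_z P_1 \cdots P_n) = P_1 \cdots P_n$.
\end{proof}

\section{The Trace as a Coend}\label{sec:trace}

\subsection{}

Explicitly, $\A(M)$ is spanned by the classes of maps $f : B \to BM$, where $B$ is a Soergel bimodule.
The relations are $[(g \otimes 1)f] = [fg]$ for $g : B' \to B$ and $f : B \to B'M$.

There are two actions of $R$ on $\A(M)$.
The \dfemph{outer} action is left multiplication on $B$.
The \dfemph{inner} action is multiplication on $M$.
For the latter, left and right multiplication agree: take $g$ above to be right multiplication on $B$.

Put $A = R \otimes_{R^W} R$ and $P = A \oplus \bigoplus_z B_z$.
Let
\[
E = \End(P), \qquad X = \Hom(P, PM).
\]
Then $X$ is an $E$-bimodule, and $\A(M) = X/[E, X]$.
Left multiplication on $P$ makes $E$ an $R$-algebra, free over $R$, and makes $X$ a module over $E^e = E \otimes_R E^{\mathrm{op}}$.

The filtration below is an algebraic counterpart of one used by Lusztig for character sheaves \cite[Prop.\ 2.6]{Lu15}.

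\begin{prop}\label{prop:filtration}
We have $\Tor_p^{E^e}(E, X) = 0$ for $p > 0$.
Moreover, $\A(M)$ has a finite filtration, natural in $M$, whose $i$th subquotient is $\bigoplus_{|z| = i} \Co_z(\nabla_z M)$.
\end{prop}

\begin{proof}
Filter $X$ by the sub-bimodules $\Hom(P, \Gamma_i(PM))$.
Since $\Hom(P, -)$ is exact on $\nabla$-exact sequences, the subquotients are direct sums of the bimodules
\[
X_z = \Co_z(PM) \otimes_R \Hom(P, \nabla_z).
\]
By Lemma \ref{lem:resolution}, $\Hom(P, F_z^-)$ is a projective resolution of the right $E$-module $\Hom(P, \nabla_z)$.
The factor $\Co_z(PM)$ is $R$-free.
For any Soergel bimodule $B$, the bimodule $\Co_z(PM) \otimes_R \Hom(P, B)$ has no higher $\Tor$ against $E$, and its $\Tor_0$ is $\Hom(P, B) \otimes_E \Co_z(PM) = \Co_z(BM)$.
So $\Tor_\ast^{E^e}(E, X_z)$ is the homology of $\Co_z(F_z^- M)$.
By Lemma \ref{lem:resolution} again, this is $\Co_z(\nabla_z M)$, placed in degree zero.
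Both claims follow.
\end{proof}

Thus $\A(M)$ is free for both actions of $R$.
By (S1), its graded rank is the trace of right multiplication by $\ch M$ on $H_W$:
\begin{equation}\label{eq:rank}
\grk \A(M) = \sum_\phi \phi(1)\, \phi_v(\ch M).
\end{equation}

\subsection{}\label{subsec:generic}

Let $K$ and $Q$ be the fraction fields of $R^W$ and $R$.
A subscript $K$ will denote the generic fiber over $R^W$.
Then $M_K$ is a direct sum of the pairwise nonisomorphic simple bimodules $Q_z = (R_z)_K$.
Let $M^\circ$ be its $Q_e$-isotypic part.

We identify $\End(Q_z)$ with $Q$ by \emph{right} multiplication, so left multiplication by $x \in \V$ corresponds to $z^{-1}x$.
We have $\Hom(Q_z, Q_z M_K) = M^\circ$, and every $Q_z$ occurs in $P_K$.
So Morita invariance and the Hochschild--Kostant--Rosenberg theorem give
\begin{equation}\label{eq:generic}
\HH_i(E, X)_K = \bigoplus_{z \in W} (M^\circ \otimes \Lambda^i \V)[z],
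\end{equation}
where $[z]$ labels the summand and Hochschild homology is taken over $\C$.
In particular, $\A(M)$ embeds in $\bigoplus_z M^\circ[z]$.

\begin{proof}[Proof of Theorem \ref{thm:trace}(1)]
Let $\V$ act on $\A(M)$ by the outer action.
Let $s \in S$ act by $[f] \mapsto [1_{B_s} \otimes f] - [f]$.
Since $(B_s)_K = Q_e \oplus Q_s$, these operators act generically by
\[
x \cdot m[z] = (z^{-1}x)m[z], \qquad s \cdot m[z] = m[sz].
\]
So they satisfy the relations of $\AW$.
Since $\A(M)$ is free over $R$, a $W$-stable graded complement to $\V\A(M)$ gives an isomorphism $\A(M) \simeq R \otimes (\A(M)/\V\A(M))$.
Hence $\A(M)$ is projective.
Finally, the Yoneda lemma gives
\[
\A(M'M) \simeq \int^{B, B'} \Hom(B', BM') \otimes \Hom(B, B'M).
\]
The right-hand side is symmetric in $M$ and $M'$, compatibly with the operators above.
\end{proof}

\subsection{}

We now realize $\HH_i(M)$ as a retract of $\HH_i(E, X)$.

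\begin{proof}[Proof of Theorem \ref{thm:trace}(2)]
\emph{Step 1.}
Since $R$ is central in $E$ and acts symmetrically on $X$, the shuffle product with $\Lambda^i \V \subseteq \HH_i(R)$ defines a map
\[
\epsilon : \A(M) \otimes \Lambda^i\V = \HH_0(E, X) \otimes \Lambda^i \V \to \HH_i(E, X).
\]
This map is defined for any $E^e$-module in place of $X$, and is natural.
For the module $E \otimes_R E$, it is bijective, because flatness gives $\HH_i(E, E \otimes_R E) = \HH_i(R, E) = E \otimes \Lambda^i\V$.
So a free resolution of $X$ over $E^e$ gives a spectral sequence
\[
\Tor_p^{E^e}(E, X) \otimes \Lambda^i \V \Longrightarrow \HH_{p+i}(E, X)
\]
with edge map $\epsilon$.
By Proposition \ref{prop:filtration}, $\epsilon$ is bijective.

\emph{Step 2.}
Map $R$ to $\End(A) \subseteq E$ by right multiplication.
Map $M$ to $\Hom(A, AM) \subseteq X$ by sending $m$ to $b \otimes b' \mapsto b \otimes mb'$, where $AM = R \otimes_{R^W} M$.
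These maps are compatible, so they induce a natural $R^W$-linear map
\[
\jmath : \HH_i(M) \to \HH_i(E, X).
\]
Choose a basis of $P$ as a right $R$-module, adapted to the summand $A$, in which the basis vectors of $A$ have the form $b \otimes 1$.
Then $E$ and $X$ embed into matrices over $R$ and $M$, respectively.
The generalized trace gives an $R^W$-linear map $\HH_i(E, X) \to \HH_i(M)$.
The images of $f \in R$ and $m \in M$ are diagonal matrices, with $|W|$ entries equal to $f$ or $m$ and all other entries zero.
So the composition of $\jmath$ with the trace is multiplication by $|W|$.
Hence $\jmath$ is split injective over $R^W$.

\emph{Step 3.}
We have $\HH_i(M)_K = M^\circ \otimes \Lambda^i\V$ and $A_K = \bigoplus_z Q_z$.
So in terms of \eqref{eq:generic},
\[
\jmath(m \otimes \lambda) = \sum_z (m \otimes \lambda)[z],
\qquad
\epsilon(m[z] \otimes \lambda) = (m \otimes z^{-1}\lambda)[z].
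\]
Thus $\epsilon^{-1}\jmath(m \otimes \lambda) = \sum_z m[z] \otimes z\lambda$.
These are exactly the $W$-invariant vectors in the generic fiber.

We conclude that $\im(\epsilon^{-1}\jmath)$ and $(\A(M) \otimes \Lambda^i\V)^W$ are direct summands of a free $R^W$-module with the same generic fiber.
So they coincide.
The resulting isomorphism is linear for the inner action of $R$, which commutes with $W$.
Hence $\HH_i(M)$ is a summand of a graded free $R$-module, and is free.
\end{proof}

\section{Hard Lefschetz}\label{sec:lefschetz}

\subsection{}

Let $\gamma_1, \ldots, \gamma_k \in \V$ be real vectors with $(\gamma_j, \gamma_j) = 2$.
Let $t_j$ be the reflection in $\gamma_j$, and put $t = t_1 \cdots t_k$.
Let $\mu : \C^k \to \V$ send the $j$th basis vector to $\gamma_j$.
Let $\Sigma$ be the upper unitriangular matrix with $\Sigma_{ij} = (\gamma_i, \gamma_j)$ for $i < j$.
Part (1) below is a form of Coxeter's classical formula for a product of reflections.

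\begin{lem}\label{lem:seifert}
\begin{enumerate}
\item $\mu \Sigma^{-1} \mu^T = 1 - t$.
\item The restriction of the alternating form $\Sigma - \Sigma^T$ to $\ker \mu$ has a radical of dimension $\dim \V^t - \dim \ker \mu^T$.
\end{enumerate}
\end{lem}

\begin{proof}
If $a = \Sigma^{-1}\mu^T x$, then $a_i = (x - \sum_{j > i} a_j\gamma_j, \gamma_i)$.
Descending induction gives $t_i \cdots t_k x = x - \sum_{j \geq i} a_j \gamma_j$, which proves (1).

Since $\Sigma + \Sigma^T = \mu^T\mu$, we have $(\Sigma - \Sigma^T)a = 2\Sigma a$ for $a \in \ker\mu$.
So such an $a$ lies in the radical if and only if $a = \Sigma^{-1}\mu^T x$ for some $x$.
By (1), $\Sigma^{-1}\mu^T x$ lies in $\ker \mu$ if and only if $x \in \V^t$.
So the radical is $\Sigma^{-1}\mu^T(\V^t)$, and $\ker \mu^T \subseteq \V^t$.
\end{proof}

\subsection{}

Choose a word for $\beta$, and let $F = F_1 \cdots F_n$ be its Rouquier complex, with differential $d$.
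Put $w_j = s_1 \cdots s_j$, so that $w_n = w$.
For $x \in \V$, set
\[
\gamma_j = w_{j-1}\alpha_{s_j}, \qquad X_j(x) = (w_j^{-1}x)^{(j)}, \qquad \delta_j = [d, \eta_j] = \tfrac12\big(\alpha_{s_j}^{(j-1)} + \alpha_{s_j}^{(j)}\big).
\]
Then
\begin{equation}\label{eq:local}
X_{j-1}(x) - X_j(x) = (x, \gamma_j)\,\delta_j,
\qquad
\big(X_{j-1}(\gamma_j) + X_j(\gamma_j)\big)\eta_j = 0.
\end{equation}
The first identity holds because $s_j$-invariants pass through $F_j$.
The second says that left and right multiplication by $\alpha_{s_j}$ agree after composing with $\eta_j$.
This holds because either the source or the target of $\eta$ is a shift of $R$.

Define
\[
\xi(x) = \sum_j (x, \gamma_j)\eta_j, \qquad u_0 = \sum_{i < j} (\gamma_i, \gamma_j)\eta_i\eta_j.
\]
Telescoping with \eqref{eq:local} gives $[d, \xi(x)] = X_0(x) - X_n(x)$ and
\[
[d, u_0] = \sum_j \big(X_0 - X_{j-1} - X_j + X_n\big)(\gamma_j)\,\eta_j = \sum_j (X_0 + X_n)(\gamma_j)\,\eta_j.
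\]

Now pass to $\A(F)$, and write $\hat x$ for the inner action of $x$.
Then $X_0(x)$ and $X_n(x)$ become the inner actions of $x$ and $w^{-1}x$.
Choose an orthonormal basis $e_1, \ldots, e_r$ of $\V$ such that $e_1, \ldots, e_c$ span $\V^w$.
The operator $\kappa = (1 + w^{-1})(1 - w^{-1})^{-1}$ on $(\V^w)^\perp$ is skew-adjoint.
So $u_1 = \frac12 \sum_{a > c} \xi(\kappa e_a)\xi(e_a)$ satisfies
\[
[d, u_1] = \sum_{a > c} (X_0 + X_n)(e_a)\, \xi(e_a).
\]
Setting $u = u_0 - u_1$, we get
\begin{equation}\label{eq:du}
[d, u] = 2\sum_{a \leq c} \hat e_a\, \xi(e_a).
\end{equation}

Let $y_1, \ldots, y_c$ be the coordinates on $\V^w$, placed in internal degree $-2$ and cohomological degree $2$.
On $\A(F)[y] = \A(F) \otimes \C[y_1, \ldots, y_c]$, define
\[
D = d + \sum_{a \leq c} y_a\, \xi(e_a), \qquad L = u + 2\sum_{a \leq c} \hat e_a\, \frac{\partial}{\partial y_a}.
\]
These operators do not depend on the basis.
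We have $D^2 = 0$, and $[D, L] = 0$ by \eqref{eq:du}.
Both are built from bimodule endomorphisms of $F$, so both commute with $\AW$.
The operator $L$ has internal degree $4$ and cohomological degree $-2$.
We define $\AY(\beta)$ to be the cohomology of $D$.

The bigraded $\AW$-module $\AY(\beta)$ depends only on $\beta$, by the argument of \cite{GH}.
Indeed, let $F'$ come from another word.
On $F[y]$ and $F'[y]$, the operator $D^2$ is $\sum_a y_a(X_0 - X_n)(e_a)$, which commutes with all bimodule maps.
Rouquier complexes are invertible, so $\Hom^\bullet(F, F')$ has cohomology only in degree $0$.
Hence a homotopy equivalence $F \to F'$ extends, order by order in $y$, to a map intertwining the operators $D$: the obstruction in order $m \geq 1$ lies in degree $1 - 2m$.
After we apply $\A$, this map is a quasi-isomorphism, since the $y$-adic filtration is finite in each bidegree.

\subsection{}

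We can now reduce the theorem to linear algebra.

\begin{proof}[Proof of Theorem \ref{thm:lefschetz}]
By Proposition \ref{prop:filtration} and Lemma \ref{lem:deodhar}, $\A(F)[y]$ has a finite filtration stable under $D$ and $L$, with subquotients $N[y]$, where $N = P_1 \cdots P_n$.
Since $D$ preserves the internal degree, the five lemma shows that the Lefschetz property passes to extensions.
So it suffices to treat each $N[y]$.

If some $P_j$ is contractible, then $N$ is acyclic, and so is $N[y]$ by the $y$-adic filtration.
Otherwise, let $J$ index the Koszul factors, and put $k = |J|$.
For $j \notin J$, the operators $\eta_j$ and $\delta_j$ vanish on $N$.
Let $\E \simeq \C^k$ have basis $\{\eta_j\}_{j \in J}$.
Then
\[
N \simeq R \otimes \Lambda \E,
\]
where $1 \otimes 1$ has internal degree $-k$.
Each $X_j(x)$ acts by a linear form.
So $d$ is contraction with a linear map $\delta : \E \to \V$, namely $\eta_j \mapsto \delta_j$.

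Apply the notation of Lemma \ref{lem:seifert} to $(\gamma_j)_{j \in J}$, so that $\xi = \mu^T$.
For $j \in J$, we have $X_{j-1}(\gamma_j) = \delta_j$ on $N$.
So \eqref{eq:local} gives $\gamma_j = \sum_{i \leq j} \Sigma_{ij}\delta_i$, that is, $\mu = \delta\Sigma$.
We also have $\delta\xi = 1 - w^{-1}$, so $t = w^{-1}$ by Lemma \ref{lem:seifert}(1).

Let $\V_0 = \ker \xi$, and let $\V_2$ be its orthogonal complement in $\V^w$.
Choose the $e_a$ compatibly.
Then $\im \delta = \V_0^\perp$.
Write
\[
\E = \E_1 \oplus \E_2 \oplus \E_3, \qquad \text{where } \E_2 = \xi(\V_2) \text{ and } \E_2 \oplus \E_3 = \ker\delta.
\]
The complex $N[y]$ is the tensor product of three complexes:
\begin{itemize}
\item the Koszul complex $\Sym(\V_0^\perp) \otimes \Lambda\E_1$, with cohomology $\C$;
\item the dual Koszul complex $\C[\V_2] \otimes \Lambda \E_2$, with cohomology $\det \E_2$;
\item the space $\Sym(\V_0) \otimes \C[\V_0] \otimes \Lambda\E_3$, with zero differential.
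\end{itemize}
So it is quasi-isomorphic to the subcomplex
\[
\mathcal{H} = \Sym(\V_0) \otimes \C[\V_0] \otimes (\det \E_2 \wedge \Lambda\E_3).
\]

On $N$, the operator $u$ is multiplication by an element of $\Lambda^2\E$.
By \eqref{eq:du}, its image $\bar u \in \Lambda^2(\E/\E_2)$ is killed by contraction with $\delta$.
Hence $\bar u \in \Lambda^2\E_3$.
It follows that $\mathcal{H}$ is stable under $L$, which acts on it by
\begin{equation}\label{eq:raising}
\bar u + 2\sum_{e_a \in \V_0} \hat e_a\, \frac{\partial}{\partial y_a}.
\end{equation}

We claim that $\bar u$ is nondegenerate in $\Lambda^2\E_3$.
View it as an alternating form on $\E_2^\perp$, which contains $(\im \xi)^\perp = \ker\mu$.
On $\ker \mu$, the form $u_1$ vanishes and the form $u_0$ is $\Sigma - \Sigma^T$.
So by Lemma \ref{lem:seifert}(2), the rank of $\bar u$ is at least $\dim \ker\mu - \dim \V_2 = \dim \E_3$.
This proves the claim.

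Therefore \eqref{eq:raising} is the raising operator of a locally finite $\mathfrak{sl}_2$-action on $\mathcal{H}$.
A monomial of degrees $a, b, l$ in $\Sym(\V_0)$, $\C[\V_0]$, $\Lambda\E_3$ has weight $h = a - b + l - \frac12\dim\E_3$, an integer.
Since $\dim \E_3 = k - (r - \dim \V_0) - \dim \V_2$, its internal degree is
\[
-k + 2\dim \V_2 + 2(a - b + l) = 2h - \rho.
\]
This gives the Lefschetz property for $N[y]$, along with the parity statement.
If $\beta$ is elliptic, then there are no variables $y_a$, and $\mathcal{H} = \Lambda \E_3$ is finite-dimensional.
\end{proof}

\section{Steinberg Stacks of Elliptic Braids}\label{sec:stacks}

\subsection{}

Let $G$ be connected and semisimple over $\C$, with Borel $B = TU$ and unipotent locus $\cU$.
Put $N = \dim U$, and fix lifts $\dot z \in G$ of the elements $z \in W$.
Let $\beta = \sigma_{s_1} \cdots \sigma_{s_n}$ be positive and elliptic, with image $w$.

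The variety $\cU(\beta)$ parametrizes tuples $(g, B_0, \ldots, B_n)$, where $g \in \cU$, the Borels $B_{j-1}, B_j$ are in relative position $s_j$, and $B_n = gB_0g^{-1}$.
The variety $\cZ(\beta)$ parametrizes such tuples together with a further Borel containing $g$.

Let $U_s$ be the root subgroup of $s \in S$.
Consider the affine space
\[
X = U\dot s_1 U \times^U \cdots \times^U U \dot s_n U \simeq U_{s_1}\dot s_1 \times \cdots \times U_{s_n}\dot s_n \times U.
\]
We write its points as $(f_1, \ldots, f_{n+1})$, and put $g = f_1 \cdots f_{n+1} : X \to G$.
Let $Y = g^{-1}(\cU)$.
Let $Z \to Y$ be the pullback of the Springer resolution.

Setting $B_0 = B$ identifies $[\cU(\beta)/G]$ with the quotient by $B$ of the locus in $B\dot s_1 B \times^B \cdots \times^B B\dot s_n B \simeq X \times T$ where the product is unipotent.
Conjugation by $U$ preserves the $T$-coordinate, and conjugation by $t \in T$ multiplies it by $w^{-1}(t)t^{-1}$.
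Since $w$ is elliptic, the action on this coordinate is transitive and $T^w$ is finite.
Hence
\[
[\cU(\beta)/G] = [Y/UT^w], \qquad [\cZ(\beta)/G] = [Z/UT^w].
\]
To pass from $Y$ or $Z$ to the corresponding stack, we take $T^w$-invariants and, in $\mathrm{H}_c^\ast$, lower degrees and weights by $2N$.

\subsection{}

Fix an invariant form on $\operatorname{Lie} G$ that is positive definite on the real span of the coroots.
The Cartan $3$-form $\Omega$ defines a class of weight $4$ in $\mathrm{H}^3(G)$.
Since $\cU$ and $X$ are contractible, we can define $\omega$ as its image under
\[
\mathrm{H}^3(G) \simeq \mathrm{H}^3(G, \cU) \xrightarrow{g^\ast} \mathrm{H}^3(X, Y) \simeq \mathrm{H}^2(Y).
\]
It has weight $\leq 4$.
It is $T^w$-invariant because $G$ is connected, so it descends to $[\cU(\beta)/G]$.

\subsection{}

A point of $Z$ is a point of $X$ together with a coset $h_0B$ such that $h_0^{-1}gh_0 \in U$.
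Define $h_jB = f_j^{-1}h_{j-1}B$ for $1 \leq j \leq n+1$.
Let $z_j \in W$ index the Bruhat cell containing $h_jB$, and let $h_j \in U\dot z_j$ be the standard representative.
Then $h_{n+1} = h_0$ and $z_n = z_0$, and
\[
f_jh_j = h_{j-1}b_j \quad \text{with } b_j \in B,
\qquad
g = h_0 b h_0^{-1} \quad\text{with } b = b_1 \cdots b_{n+1}.
\]
The sequences $(z_j)$ partition $Z$ into locally closed strata, which can be ordered so that their partial unions are closed.

Given $h_{j-1}$, with $j \leq n$, a computation in $\mathrm{SL}_2$ shows that there are three cases for $f_j \in U_{s_j}\dot s_j \simeq \mathbf{A}^1$:
\begin{itemize}
\item \emph{Up:} $z_j = s_jz_{j-1} > z_{j-1}$, and $f_j$ is arbitrary.
\item \emph{Down:} $z_j = s_jz_{j-1} < z_{j-1}$, and $f_j$ is one specific point.
\item \emph{Stay:} $z_j = z_{j-1} > s_jz_{j-1}$, and $f_j$ lies in the complement $\mathbf{G}_m$ of that point.
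\end{itemize}
In the first two cases, the $T$-component of $b_j$ is constant.
In the third, it is a constant times $\gamma_j^\vee(a_j)$, where $\gamma_j^\vee = z_j^{-1}\alpha_{s_j}^\vee$ and $a_j$ is a coordinate on $\mathbf{G}_m$.
Also, $b_{n+1} \in U$.

Fix a stratum $Z'$ with $k$ stays.
It has $(n-k)/2$ ups.
The element $h_0$ ranges over $\mathbf{A}^{|z_0|}$.
The element $f_{n+1} \in U$ is constrained only by $f_{n+1}h_0B = h_nB$, so it ranges over $\mathbf{A}^{N - |z_0|}$.
The remaining condition is $b \in U$.
So
\begin{equation}\label{eq:stratum}
Z' \simeq \mathbf{A}^{N + (n-k)/2} \times \Big\{(a_j) \in \mathbf{G}_m^k : \prod \gamma_j^\vee(a_j) = \text{const}\Big\}.
\end{equation}
At a stay, $z_j = s_jz_{j-1}t_j$, where $t_j$ is the reflection in $\gamma_j^\vee$.
Since $z_n = z_0$, the ordered product of the $t_j$ is $z_0^{-1}wz_0$, which is elliptic.
In particular, the $\gamma_j^\vee$ span $\operatorname{Lie} T$.
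So the second factor of \eqref{eq:stratum} is a nonempty finite union of translates of a torus of dimension $k - r$.

\begin{lem}\label{lem:form}
Up to sign, $\omega|_{Z'}$ is the class of $\frac12\sum_{i < j} (\gamma_i^\vee, \gamma_j^\vee)\, d\log a_i \wedge d\log a_j$, where the sum runs over pairs of stays.
\end{lem}

\begin{proof}
For maps $f, f'$ from a manifold to $G$, put $(f|f') = \frac12(f^{-1}df \wedge df'\,{f'}^{-1})$.
Put $(f_1|\cdots|f_m) = \sum_{j \geq 2} (f_1 \cdots f_{j-1}|f_j)$.
With $\Omega$ suitably normalized, we have the standard identities
\[
d(f|f') = f^\ast\Omega + {f'}^\ast\Omega - (ff')^\ast\Omega,
\qquad
(\cdots|f|f'|\cdots) = (\cdots|ff'|\cdots) + (f|f').
\]
The form $\Omega$ vanishes on every translate of $B$, so its pullbacks by $f_j$, $h_j$, $b_j$, and $b$ vanish.
Thus $-(f_1|\cdots|f_{n+1})$ is a primitive of $g^\ast\Omega$ on $X$.

The map $Z' \to \cU$ factors through the contractible manifold $U\dot z_0 \times U$ of pairs $(h_0, b)$.
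On that manifold, $(g|h_0) - (h_0|b)$ is a primitive of $g^\ast\Omega$.
By naturality of relative cohomology, $\pm\omega|_{Z'}$ is the class of the difference of the two primitives, namely $(f_1|\cdots|f_{n+1}|h_0) - (h_0|b)$.
Move $h_0 = h_{n+1}$ to the left using $f_jh_j = h_{j-1}b_j$.
The difference becomes
\[
(b_1|\cdots|b_{n+1}) + \sum_j \lambda_j, \qquad \text{where } \lambda_j = (f_j|h_j) - (h_{j-1}|b_j).
\]
Each $\lambda_j$ is pulled back from a closed form on the variety of allowed pairs $(f_j, h_{j-1})$.
That variety is an affine space, or the product of one with $\mathbf{G}_m$.
It has no $\mathrm{H}^2$, so $\lambda_j$ is exact.
Finally, $(b_1|\cdots|b_{n+1})$ depends only on the $T$-components of the $b_j$, and equals the stated form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stacks}]
Rescale the $\gamma_j^\vee$ to have square length $2$.
By Lemmas \ref{lem:form} and \ref{lem:seifert}(2), $\omega$ restricts to the class of a nondegenerate invariant $2$-form on each torus in \eqref{eq:stratum}.

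Put $m = k - r$ and $l = N + (n-k)/2$.
For each component of $Z'$, the group $\mathrm{H}_c^{2l + m + i}$ is the $i$th exterior power of $\mathrm{H}^1$, and is pure of weight $2l + 2i$.
So $\mathrm{H}_c^\ast(Z')$ has the Lefschetz property, centered at the weight $2l + m = d + 2N$.
This center is the same for every stratum.
The long exact sequences of the stratification are compatible with $\omega$ and strict for weights.
By the five lemma, $\mathrm{H}_c^\ast(Z)$ has the same property, and has only even weights.

Next, $\mathrm{H}_c^\ast(Z)$ is the compactly supported cohomology of $Y$ with coefficients in the pullback of the unshifted Springer sheaf.
The group $W$ acts on this sheaf, and the invariants form the constant sheaf.
So $W$ commutes with $\omega$ and $T^w$, and $\mathrm{H}_c^\ast(Z)^W = \mathrm{H}_c^\ast(Y)$.
Taking invariants gives the claims about cohomology.

Lastly, $\dim Z = d + N$, the maximum being attained when every $z_j$ is $w_0$.
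The variety $Y$ is the image of $Z$, and is cut out of $X$ by $r$ equations.
So it also has dimension $d + N$.
\end{proof}

\section{The Character of the Trace}\label{sec:characters}

\subsection{}

Define a $\mathbf{Z}[v^{\pm1}]$-linear map $\Theta$ on $H_W$ by letting $\Theta(\ch M)$ be the graded character of the $W$-module $\A(M)/\V\A(M)$.
By Theorem \ref{thm:trace}(1), $\A(M)$ has character $\Theta(\ch M)[\Sym \V]$, and $\Theta$ is a trace.
So we can write
\[
\Theta = \sum_\psi \Theta_\psi\, \psi, \qquad \Theta_\psi = \sum_\phi m_{\phi\psi}\,\phi_v, \qquad m_{\phi\psi} \in \C(v).
\]
Theorem \ref{thm:fourier} asserts that $m_{\phi\psi} = \{\phi, \psi\}$.

Let $\Feg_\phi$ and $\Deg_\phi$ be the fake and generic degrees.
Let $\mathbf{s}_\phi = \Deg_\phi^{-1}\sum_z q^{|z|}$ be the Schur element, so that $\tau = \sum_\phi \phi_v/\mathbf{s}_\phi$.
We have
\begin{equation}\label{eq:two}
\sum_\psi m_{\phi\psi}\,\psi(1) = \phi(1), \qquad \sum_\psi m_{\phi\psi}\Feg_\psi = \Deg_\phi.
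\end{equation}
The first identity is \eqref{eq:rank}.
For the second, Theorem \ref{thm:trace}(2) and (S3) show that $\A(M)^W = \HH_0(M)$ is free of graded rank $\tau(\ch M)$.
Compare the coefficients of $\phi_v$.

We will use two groups of standard facts.
Let $\varepsilon$ be the sign character, and let $\mathbf{c}(\phi) = \phi(1)^{-1}\sum_t \phi(t)$, where $t$ runs over reflections, be the \dfemph{content} of $\phi$.
\begin{itemize}
\item[(C1)] Write $y \leq_{LR} z$ for the preorder generated by the relation that $C_y$ occurs in $H_WC_zH_W$.
Each irreducible character belongs to a two-sided cell, so we get a preorder $\preceq$ on characters.
Its equivalence classes are Lusztig's families, and multiplication by $\varepsilon$ reverses it \cite[Ch.\ 5]{Lu84}, \cite{Ge}.
\item[(C2)] The content and the degree of $\mathbf{s}_\phi$ are constant on families.
The pairing $\{-,-\}$ is block-diagonal for the families, is multiplicative in $W$, and satisfies the second identity in \eqref{eq:two}.
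See \cite[Appendix A]{Tr}.
\end{itemize}

\subsection{}

The next lemma allows $\V^W \neq 0$.
After it, $\V$ is again the reflection representation.

\begin{lem}\label{lem:cells}
If $\Theta_\psi(C_z) \neq 0$, then $\psi$ occurs in the ideal of $\C[W]$ spanned by the elements $C_y|_{v=1}$ with $y \leq_{LR} z$.
Consequently, $m_{\phi\psi} \neq 0$ implies $\psi \preceq \phi$.
\end{lem}

\begin{proof}
The map $\AW \to \A(R)$ sending $1$ to $[1_R]$ is injective by \S\ref{subsec:generic}, hence bijective by \eqref{eq:rank}.
Under it, $[1_{B_y}]$ corresponds to $C_y|_{v=1}$.

Let $M = B_z$, and let $\A'(M) = \int^{B} \Hom(MB, B)$.
By adjunction, this is the left--right mirror image of $\A$, evaluated at $B_{z^{-1}}$.
So it is free over $R$ for right multiplication on $B$, and its graded rank is given by \eqref{eq:rank} for $C_{z^{-1}}$.
For $f : B \to BM$ and $g : MB' \to B'$, put
\[
\langle f, g\rangle = [(1_B \otimes g)(f \otimes 1_{B'})] \in \A(R) = \AW.
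\]
This defines a pairing between $\A(M)$ and $\A'(M)$, which is $\AW$-linear in $f$.
Its coefficient of $e \in W$ is an $R$-bilinear form.
Generically, this form pairs $M^\circ[y]$ with $(M^\circ)^\ast[y^{-1}]$, so it is nondegenerate.

The degree of its determinant is the sum of the degrees of homogeneous bases of $\A(M)$ and $\A'(M)$.
Both graded ranks are invariant under $v \mapsto v^{-1}$, because the structure constants of the Kazhdan--Lusztig basis are.
So the determinant is a nonzero constant, and the form is perfect.
An $\AW$-linear map $\A(M) \to \AW$ is determined by its coefficient of $e$.
So every such map has the form $\langle -, g\rangle$.

Suppose that $\Theta_\psi(C_z) \neq 0$, and let $e_\psi \in \C[W]$ be a primitive idempotent for $\psi$.
A shift of $\AW e_\psi$ is a summand of $\A(M)$.
So $e_\psi = \langle f, g\rangle$ for some homogeneous $f$ and $g$.
By the trace relation, $e_\psi$ is the class of a degree-zero endomorphism of $BMB'$.
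This bimodule is a sum of shifts of $B_y$ with $y \leq_{LR} z$.
The class of an endomorphism is the sum of the classes of its diagonal entries, and these are scalars by (S4).
This proves the first claim.

It follows that $\Theta_\psi$ vanishes on the ideal spanned by the $C_z$ whose cell is not above that of $\psi$.
Over $\C(v)$, that ideal is the sum of the matrix blocks of the $\phi_v$ with $\psi \not\preceq \phi$.
This proves the second claim.
\end{proof}

\begin{prop}\label{prop:blocks}
The matrix $(m_{\phi\psi})$ is block-diagonal for the families.
Its entries are regular at $v = 0$ and $v = \infty$.
\end{prop}

\begin{proof}
Let $\dagger$ be the ring automorphism of $H_W$ that fixes braids and sends $v \mapsto -v^{-1}$.
For elliptic $\beta$, Theorem \ref{thm:lefschetz} shows that $v^r\Theta(\beta)[\Sym\V]$ is a $\dagger$-invariant Laurent polynomial.
As a rational function, $v^r[\Sym \V]$ is multiplied by $\varepsilon$ under $\dagger$.
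So $\Theta(\beta)^\dagger = \varepsilon\Theta(\beta)$.

Elliptic braids span $H_W$ over $\C(v)$.
Indeed, suppose that $\V^w \neq 0$, and take a reflection $t$ that does not fix $\V^w$ pointwise.
Then $\dim \V^{wt} < \dim \V^w$.
If $\sigma$ is a conjugate of a generator that lifts $t$, then $(v - v^{-1})\beta = \beta\sigma - \beta\sigma^{-1}$.

We deduce that $\Theta(h^\dagger)^\dagger = \varepsilon\Theta(h)$ for all $h$.
Equivalently,
\begin{equation}\label{eq:dagger}
m_{\phi^\dagger,\, \varepsilon\psi}(v) = m_{\phi\psi}(-v^{-1}),
\qquad \text{where } \phi_v^\dagger(h) = \phi_v(h^\dagger)^\dagger.
\end{equation}
At $v = 1$, the element $C_z^\dagger$ is the sign twist of $\pm C_z$.
So $\phi^\dagger$ lies in the family of $\varepsilon\phi$.
If $m_{\phi\psi} \neq 0$, then Lemma \ref{lem:cells} and \eqref{eq:dagger} give both $\psi \preceq \phi$ and $\varepsilon\psi \preceq \varepsilon\phi$.
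By (C1), $\phi$ and $\psi$ lie in the same family.

For the second claim, we use leading coefficients in the manner of \cite[Ch.\ 5]{Lu84}.
Fix a family $\cF$, and let $2a$ be the common degree in $v$ of its Schur elements.
For $\phi \in \cF$, the values $\phi_v(\sigma_z) = \phi_v(\sigma_{z^{-1}})$ have real coefficients, and $\sum_z \phi_v(\sigma_z)^2 = \phi(1)\mathbf{s}_\phi$ \cite[Ch.\ 7--9]{GP}.
So $\phi_v(\sigma_z) = O(v^a)$ as $v \to \infty$.
The transition matrices between $\{\sigma_z\}$ and $\{C_z\}$ have entries in $\mathbf{Z}[v^{-1}]$.
So by \eqref{eq:two} and block-diagonality,
\[
\sum_{\psi \in \cF} \psi(1)\,\Theta_\psi(C_z) = \sum_{\phi \in \cF} \phi(1)\,\phi_v(C_z) = O(v^a).
\]
Each $\Theta_\psi(C_z)$ has nonnegative coefficients, so each is $O(v^a)$.
Hence so is $\Theta_\psi(\sigma_z)$ for $\psi \in \cF$.
By Schur orthogonality,
\[
\phi(1)\,\mathbf{s}_\phi\, m_{\phi\psi} = \sum_z \Theta_\psi(\sigma_z)\,\phi_v(\sigma_{z^{-1}}) = O(v^{2a}).
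\]
Thus $m_{\phi\psi}$ is regular at $\infty$.
By \eqref{eq:dagger}, it is also regular at $0$.
\end{proof}

\subsection{}\label{subsec:weyl}

Suppose that $W$ is the Weyl group of $G$.
We compare $\A$ with the geometric construction, using $\ell$-adic coefficients as in \cite{Tr}.
Let $\mathsf{CH}$ be the horocycle functor, and let $\cG = \mathsf{CH}(R)$ be the Grothendieck--Springer sheaf.

Ho--Li \cite{HL} identify the categorical trace of complexes of Soergel bimodules with the category of graded unipotent character sheaves, in such a way that the universal trace is $\mathsf{CH}$.
In the categorical trace, morphisms from the image of $R$ to the image of $M$ are computed by the Hochschild complex of $(E, X)$ \cite{GHW}, \cite[Thm.\ 3.8.5]{GKRV}.
Hochschild degree zero corresponds to the classes whose weight equals their degree.
So there is a natural isomorphism
\begin{equation}\label{eq:geometric}
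\A(M) \simeq \bigoplus_n \grw_n \Hom^n(\cG, \mathsf{CH}(M)).
\end{equation}

The Springer action makes the right-hand side an $\AW$-module \cite[Thm.\ 1]{Tr}, where we exchange left and right modules by inversion in $W$.
The case $M = R$ shows that the two module structures differ by a graded automorphism of $\AW$.
This automorphism fixes $R$, which acts on both sides through $\End(R)$.
So it multiplies each $z \in W$ by $\chi(z)$, for some linear character $\chi$.
For $M = B_{w_0}$, both sides are generated by $W$-invariants: the left by Lemma \ref{lem:cells}, and the right because $\mathsf{CH}(M)$ is a sum of shifted constant sheaves.
Hence $\chi = 1$, and \eqref{eq:geometric} is $\AW$-linear.

By \cite[\S 6]{Tr} and Verdier duality, Trinh's contravariant functor is thus $\A$ precomposed with the duality that fixes each $B_z$.

\subsection{}

We can now identify the matrix $(m_{\phi\psi})$.

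\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Both $\A$ and $\{-,-\}$ are multiplicative in $W$, so we may assume that $W$ is irreducible.

Suppose that $W$ is a Weyl group.
Let $\cG_\psi$ be the simple summand of $\cG$ indexed by $\psi$.
Character sheaves that are not summands of $\cG$ are orthogonal to it.
So by \eqref{eq:geometric}, $\Theta_\psi(C_z)$ is the graded multiplicity of $\cG_\psi$ in $\mathsf{CH}(B_z)$.
By Lusztig's formula, as recalled in \cite[\S 7]{Tr}, this multiplicity is $\sum_\phi \{\phi, \psi\}\phi_v(C_z)$.

Now suppose that $W$ has type $H_3$, $H_4$, or $I_2(m)$.
An element $g \in W$ is \dfemph{regular} if it has an eigenvector with trivial stabilizer.
If $\zeta$ is the eigenvalue, then $\psi(g) = \Feg_\psi(\zeta^{-1})$ for all $\psi$ \cite{Sp}.
By Brou\'e--Michel \cite{BM}, there are a power $\beta$ of a root of the full twist and a number $\nu \in \mathbf{Q}$ such that
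\[
\phi_v(\beta) = q^{\nu\mathbf{c}(\phi)}\phi(g) \quad \text{for all } \phi.
\]
See also \cite[\S 9]{Tr}.
Fix a family $\cF$ and $\psi \in \cF$.
By Proposition \ref{prop:blocks} and (C2),
\[
\sum_{\phi \in \cF} m_{\phi\psi}\,\phi(g) = q^{-\nu\mathbf{c}(\psi)}\Theta_\psi(\beta).
\]
The right-hand side has no poles away from $0$ and $\infty$, and the left-hand side has none at $0$ or $\infty$.
So both are constant.

Unless $W$ has type $I_2(m)$ with $m$ even, Lemma \ref{lem:regular} shows that the characters in $\cF$ are linearly independent on regular elements.
So the $m_{\phi\psi}$ are constant.
It also follows that the fake degrees of the characters in $\cF$ are linearly independent.
Now \eqref{eq:two} and (C2) force $m_{\phi\psi} = \{\phi, \psi\}$.

Finally, let $m$ be even and $S = \{s, t\}$.
Let $\delta$ be the linear character with $\delta(s) = 1$ and $\delta(t) = -1$, and put $\delta' = \varepsilon\delta$.
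We need one more value of $\Theta$.
Let $\A_s$ be the functor $\A$ for the group $\langle s \rangle$ acting on $\V$.
The natural map $\Ind_{\langle s\rangle}^W \A_s(B_s) \to \A(B_s)$ is generically bijective, hence injective.
By \eqref{eq:rank}, it is bijective.
Lemma \ref{lem:cells} and \eqref{eq:rank} for $\langle s \rangle$ now give $\Theta(C_s) = (v + v^{-1})\Ind_{\langle s\rangle}^W 1$.
Subtracting the analogous formula for $t$ gives
\begin{equation}\label{eq:dihedral}
\sum_\psi (m_{\delta\psi} - m_{\delta'\psi})\,\psi = \delta - \delta'.
\end{equation}
Together with Lemma \ref{lem:regular}, this shows that the $m_{\phi\psi}$ are again constant.
By \eqref{eq:two} and (C2), there are scalars $n_\phi$ such that
\[
\sum_\psi (m_{\phi\psi} - \{\phi, \psi\})\,\psi = n_\phi(\delta - \delta').
\]
Both matrices are invariant under the diagram automorphism, which swaps $\delta$ with $\delta'$ and fixes the other characters.
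So $n_{\delta'} = -n_\delta$, and the other $n_\phi$ vanish.
Lusztig's matrix satisfies $\{\delta, \delta\} - \{\delta', \delta\} = 1$ \cite{Lu94}.
Comparing with \eqref{eq:dihedral} gives $n_\delta = n_{\delta'}$, so both vanish.
\end{proof}

\appendix

\section{Characters on Regular Elements}\label{sec:regular}

\begin{lem}\label{lem:regular}
Let $W$ have type $H_3$, $H_4$, or $I_2(m)$.
Then the irreducible characters of a given content are linearly independent as functions on the regular elements, except in type $I_2(m)$ with $m$ even.
In that type, any relation is a multiple of $\delta - \delta' = 0$.
\end{lem}

\begin{proof}
\emph{Type $I_2(m)$.}
All characters other than $1$ and $\varepsilon$ have content zero.
Every rotation is regular.
On the rotation subgroup, the characters of content zero have disjoint sets of constituents, except that $\delta$ and $\delta'$ agree.

\emph{Type $H_3$.}
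Here $W$ is the product of the alternating group $\mathfrak{A}_5$ with $\{\pm 1\}$.
Characters of equal content come in pairs of degree $3$ or $4$.
The members of a pair differ on an element of order $5$ or on $-1$, respectively.
These elements and the identity are regular.

\emph{Type $H_4$.}
Let $I \subseteq \mathrm{SL}_2(\C)$ be the binary icosahedral group, so that $I/\{\pm1\} = \mathfrak{A}_5$.
Then $\V = \C^2 \otimes \C^2$.
The group $W$ is generated by the image $W^+$ of $I \times I$ and the reflection that swaps the factors.

A vector $p \otimes p'$ can be fixed by a reflection only if $[p], [p'] \in \mathbf{P}^1$ lie in the same $I$-orbit.
If it is fixed by no reflection, then its stabilizer is trivial.
The nontrivial point stabilizers in $\mathfrak{A}_5$ have orders $2$, $3$, and $5$.
So $(l, l') \in W^+$ is regular, except possibly when $l$ and $l'$ have the same order $> 1$ in $\mathfrak{A}_5$.

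Each irreducible character $\chi$ of $I$ gives two extensions of $\chi \boxtimes \chi$ to $W$.
Their values on the $60$ reflections are $\pm\chi(1)$, so their contents are $\pm 60/\chi(1)$.
Those of a given content come from distinct $\chi$, so they are independent on the regular elements $(l, 1)$.

The remaining characters are induced from $\chi \boxtimes \chi'$ with $\chi \neq \chi'$, and have content zero.
Let $f$ be a linear combination of them that vanishes on regular elements.
Then $f$ is supported on $W^+$, is symmetric in $(l, l')$, and is orthogonal to every $\chi \boxtimes \chi$.
We may assume that $f$ is even or odd under $-1 \in W$.

Let $g_2, g_3, g_5 \in I$ have eigenvalues $e^{\pm i\pi/2}$, $e^{\pm i\pi/3}$, $e^{\pm i\pi/5}$, and put $g_5' = g_5^3$.
Then $f$ is determined by its values at the five pairs below.
If $f$ is odd, then it also vanishes at $(g_2, g_2)$, since $g_2$ is conjugate to $-g_2$.
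With $\varphi = \frac12(1 + \sqrt5)$, the values of $\chi \boxtimes \chi$ are:
\[
\begin{array}{c|c|ccccc}
 & \chi(1) & (g_2, g_2) & (g_3, g_3) & (g_5, g_5) & (g_5', g_5') & (g_5, g_5')\\ \hline
 & 1 & 1 & 1 & 1 & 1 & 1\\
 & 3 & 1 & 0 & \varphi^2 & \varphi^{-2} & -1\\
\text{even} & 3 & 1 & 0 & \varphi^{-2} & \varphi^{2} & -1\\
 & 4 & 0 & 1 & 1 & 1 & 1\\
 & 5 & 1 & 1 & 0 & 0 & 0\\ \hline
 & 2 & & 1 & \varphi^2 & \varphi^{-2} & -1\\
\text{odd} & 2 & & 1 & \varphi^{-2} & \varphi^{2} & -1\\
 & 4 & & 1 & 1 & 1 & 1\\
 & 6 & & 0 & 1 & 1 & 1
\end{array}
\]
Orthogonality says that the values of $f$, weighted by class sizes, lie in the kernel of the relevant block.
In each block, the rows without $\varphi$ force the entries at $(g_2, g_2)$ and $(g_3, g_3)$ to vanish.
The last three entries $x, x', x''$ then satisfy $x = x'$, $2x + x'' = 0$, and $3x - x'' = 0$.
So $f = 0$.
\end{proof}

\end{document}
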